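# Dimension and identifiability of latent class models with five or more categorical variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimension of the latent class model for five or more categorical variables with arbitrary numbers of modalities. The formula holds whenever the model has fewer parameters than the saturated table, and for every number of classes once the table has more than 15,000 cells. It shows that parameter counting decides local identifiability, unless one variable is so large that the model reduces to a matrix factorization. This proves the Abo–Ottaviani–Peterson conjecture for five or more factors, apart from the saturation question in finitely many small tables. Consequences include generic identifiability up to one class from the limit, and an exact threshold for posterior consistency of the number of classes. The proof degenerates the model to a scroll over an elliptic curve.

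## 1 Introduction

Model-based clustering of nominal data rests on the latent class model (LCM), a mixture of $L$ product distributions. If the $p$ variables have $m_1,\dots,m_p$ modalities, the table has $N=\prod_j m_j$ cells. The model has $LD-1$ parameters, where $D=1+\sum_j(m_j-1)$.

Goodman (1974) observed that this count can mislead: three classes on four binary variables have 14 parameters but dimension 13. The true dimension decides whether classes can be recovered, and it gives the degrees of freedom of goodness-of-fit tests.

The question also matters for Bayesian clustering. Argiento, Filippi-Mazzola and Paci (2022) base the identifiability and consistency theory of their Hamming mixture on a condition of Allman, Matias and Rhodes (2009). For binary data, that condition allows about $\sqrt N$ classes, whereas the count suggests $N/D$.

Geometrically, the LCM is a secant variety of a Segre variety. Abo, Ottaviani and Peterson (2009) conjectured a complete list of the cases where the count fails. For $p\ge5$ the list contains only *unbalanced* tables, in which one variable dominates. Abo, Brambilla, Galuppi and Oneto (2024) single out the case of five or more factors as an open question, in the wider Segre–Veronese setting. The closest results are the following.

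- Catalisano, Geramita and Gimigliano (2008, 2011) settled unbalanced tables and binary tables.
- Chiantini, Ottaviani and Vannieuwenhoven (2014) verified by computer the tables with $N\le15000$, when $LD<N$.
- Blomenhofer and Casarotti (2023) proved the count correct for $L\le N/D-D$ and for $L\ge N/D+D$. This leaves open a window around the threshold.

We close that window for $p\ge5$ and $N>15000$. The known inductive method distributes the classes among the slices of the table, and loses the remainder of an integer division. We absorb this remainder with vector bundles on an elliptic curve, where every rational slope is available.

Section 2 presents the tools, Section 3 states the results, and Section 4 discusses their limits. All proofs are in the Supplementary materials that follow.

## 2 Background and methods

### 2.1 Terracini's lemma

Order the variables so that $2\le m_1\le\dots\le m_p$, and put
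$$b=m_{p-1},\qquad c=m_p,\qquad N'=N/c,\qquad d=D-c .$$
Let $\mathcal M_L$ be the set of distributions with $L$ classes.

A *block* $Z$ is a set of variables. It has *size* $M=\prod_{j\in Z}m_j$ and *dimension* $z=\sum_{j\in Z}(m_j-1)$. Give variable $j$ a group of $m_j-1$ complex coordinates. Let $V_Z$ be the $M$-dimensional space of polynomials of degree at most one in each group. This space is translation invariant, and its monomials are squarefree. A *simple point* imposes the vanishing of a function, and a *double point* also imposes the vanishing of its gradient.

For spaces $K_1,\dots,K_c$ of functions on a $d$-dimensional manifold, consider
$$\Theta:\ \bigoplus_\alpha K_\alpha\to\mathbb C^{LD},\qquad F\mapsto\big(F(y_i),\ \lambda_i\cdot dF(y_i)\big)_{i\le L},$$
with points $y_i$ and vectors $\lambda_i\in\mathbb C^c$. By Terracini's lemma, $\dim\mathcal M_L+1$ is the generic rank of $\Theta$ when every $K_\alpha$ is $V_{Z_0}$, where $Z_0=\{1,\dots,p-1\}$.

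We say that $K$ *degenerates* to $H$ if there are local isomorphisms $\psi_\varepsilon$, and bases of $K$ whose pullbacks by $\psi_\varepsilon$ converge to a basis of $H$. If all the $K_\alpha$ degenerate through the same maps, the generic rank of $\Theta$ can only drop in the limit.

### 2.2 Elliptic scrolls

Let $E$ be the elliptic curve $Y^2=X^3+1$, with origin $\infty$. Sections of a rank $d$ bundle $\mathcal E$ on $E$ are functions on the associated scroll. Locally they have the form $f(P)+\sum_{i<d}\zeta_ig_i(P)$.

**Proposition 1.** *Let $L\ge c$. Suppose that every quotient of $\mathcal E$ has positive slope, at least $1+(\deg\mathcal E-L)/d$. Then $\Theta$ has generic rank $\min\{c\deg\mathcal E,\,LD\}$ on $H^0(\mathcal E)^c$.*

The proof is in Section S1. Terracini's lemma has been combined with elementary transformations of bundles before; see Choe and Hitching (2015).

### 2.3 Jets along a cusp

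A *chart* is a local holomorphic coordinate system $(x,y,w_2,\dots,w_{z-1})$ centered at a point of $\mathbb C^z$. Put $w_1=y^2-x^3$, $e_{2i}=x^i$ and $e_{2i+3}=x^iy$. There is no $e_1$. Every germ has a unique expansion in the monomials $e_sw^\alpha$.

Let $J_{\nu,h}$ record the coefficients of $e_s$ for $s\le h$, and of $e_sw_i$ for $s\le\nu$. There are $h+\nu(z-1)$ of them. Write $\bar\nu=\nu$ if $\nu\ge2$, and $\bar\nu=0$ if $\nu=1$. A space $K$ *carries* $(\nu,h)$ if $J_{\nu,h}$ is surjective on $K$ in a general chart.

**Proposition 2.** *Let $h\ge\max(\bar\nu+6,2\bar\nu)$. If $J_{\nu,h}$ is bijective on $K$ in some chart, then $K$ degenerates to $H^0\big(\mathcal O(h\infty)\oplus\mathcal O(\bar\nu\infty)^{z-1}\big)$. The maps $\psi_\varepsilon$ depend only on $\nu$, $h$ and the chart.*

**Proposition 3.** *Let $K\subset V_Z$ and $z\ge3$.*

*(i) If $\dim K\ge2z+2$ and a general double point imposes $z+1$ conditions on $K$, then $K$ carries $(1,6)$.*

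*(ii) If $K$ carries $(\nu,2\nu+4)$, then it carries $(\nu,h)$ whenever $h+\nu(z-1)\le\dim K$.*

Now add to $Z$ a variable with $a$ modalities and coordinates $u_1,\dots,u_{a-1}$, and put $u_0=1$. We call the summands of $\bigoplus_\beta K_\beta u_\beta$ *layers*.

**Proposition 4.** *Let $\nu'\le\nu\le a\nu'$, $\nu\ge2$ and $\ell\ge\max(\nu+\nu',\nu+2,\bar\nu'+6)$. Suppose that every $K_\beta\subset V_Z$ carries $(\nu',\ell)$. Then $\bigoplus_\beta K_\beta u_\beta$ carries $(\nu,h)$, where $h=\ell+(a-1)\nu'$ if $\nu'\ge2$ and $h=\ell+a$ if $\nu'=1$. The conclusion persists if we add further layers on which the coefficients of $e_s$, $s\le\nu$, are independent.*

Propositions 2–4 are proved in Section S2.

## 3 Identifiability and consistency

**Theorem 3.1.** *Let $p\ge5$ and $L_*=\min\{L,c,N'\}$. If $LD<N$, or if $N>15000$, then*
$$\dim\mathcal M_L=\min\{LD,\ L_*(N'+c-L_*)\}-1 .$$

The second term is the dimension of the $N'\times c$ matrices of rank at most $L$. For a *balanced* table, meaning $c\le N'-d$, the formula reads $\min\{LD,N\}-1$. The proof is in Sections S3–S5. Goodman's example shows that five variables are needed.

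**Theorem 3.2.** *Let $p\ge5$.*

*(i) Suppose $LD\ne N$. The LCM is generically locally identifiable if and only if $LD<N$ and $L\le N'-d$.*

*(ii) If $(L+1)D\le N$ and $L<N'-d$, the LCM is generically identifiable up to label switching.*

*(iii) Let the table be balanced, with $N>15000$. Give every $L\ge1$ positive prior mass, and give the parameters positive continuous prior densities. If $L^*D<N$, the posterior of $L$ converges almost surely to a point mass at $L^*$, for almost every parameter with $L^*$ classes. If $L^*D\ge N$, this fails for almost every such parameter.*

The proof is in Section S6.

For example, a $2\times3\times5\times30\times40$ table has $N=36000$ and $D=76$. The model is locally identifiable exactly for $L\le473$, is identifiable for $L\le472$, and has full dimension from $L=474$. The bound of Blomenhofer and Casarotti stops at $L=397$.

## 4 Discussion

With five or more variables, the only structural obstacle to locally identifying an unsaturated LCM is a dominant variable. We have not settled the following cases:

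- tables with three or four variables;
- saturation, that is $LD\ge N$, in the finitely many tables with $p\ge5$ and $N\le15000$;
- global identifiability at the largest locally identifiable $L$.

Our theorems concern the unrestricted LCM. For binary variables this is the Hamming mixture, up to a null set. With more modalities the Hamming mixture is a lower-dimensional submodel, and generic statements do not pass to it automatically.

## Supplementary materials

### S1 Proof of Proposition 1

We use the following facts about bundles on $E$ (Atiyah, 1957; Tu, 1993).

- Stable bundles have coprime rank and degree, and those of a given slope are classified by their determinants.
- The stable factors of a semistable bundle vary algebraically in families.
- Tensor products of semistable bundles are semistable.
- A semistable bundle has $H^1=0$ in positive degree and $H^0=0$ in negative degree.

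A bundle $\mathcal H$ whose quotients all have slope at least one is generically generated by sections, because $H^1(\mathcal H(-P))=0$ for general $P$.

The point $y_i$ is a covector on $\mathcal E$ at some $P_i\in E$. Let $\mathcal E'\subset\mathcal E$ be the kernel of these covectors, and let $\mathcal C\subset\mathcal O^c$ be the kernel of the $\lambda_i$ at the $P_i$. A section vanishes at all $y_i$ exactly when it lies in $\mathcal E'$. It then vanishes doubly at $y_i$ exactly when it is zero in the fiber of $\mathcal E'$ at $P_i$. Hence
$$\ker\Theta=H^0(\mathcal E'\otimes\mathcal C),\qquad \deg(\mathcal E'\otimes\mathcal C)=c\deg\mathcal E-LD .$$

Let $\mathcal G$ be any semistable bundle of rank $d$ and degree $\deg\mathcal E-L$. Then $\mathcal Hom(\mathcal G,\mathcal E)$ is generically generated, so $\mathcal G$ embeds in $\mathcal E$. The Quot scheme of subsheaves of colength $L$ is irreducible. Therefore the general $\mathcal E'$ is semistable, and its stable factors form a general tuple. The same argument makes $\mathcal C$ semistable, since $L\ge c$. This settles the case of nonzero degree.

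In degree zero, write $L/c=L_0/c_0$ in lowest terms. Choose the $\lambda_i$ in blocks, so that $\mathcal C$ is a sum of stable bundles $\mathcal C_S$ of rank $c_0$. Each has determinant $\mathcal O(-P_S)$, where $P_S$ is the sum of a set $S$ of $L_0$ of the points. Let $\xi_1,\xi_2,\dots$ be the determinants of the stable factors of $\mathcal E'$. Then $H^0(\mathcal E'\otimes\mathcal C_S)=0$ unless $\mathcal O(P_S)$ is one of the $\xi_i$.

Suppose this happens for general points. By symmetry it then happens for every $S$ of size $L_0$, and the classes $P_S$ are distinct. Sum over $S$ and use $\sum_iP_i=\det\mathcal E-\sum_i\xi_i$. We obtain, for some index set $I$,
$$\sum_{i\in I}\xi_i+\kappa\sum_i\xi_i=\kappa\det\mathcal E,\qquad\kappa=\binom{L-1}{L_0-1}.$$
A general tuple satisfies no such relation. ∎

### S2 Proofs of Propositions 2–4

**Proof of Proposition 2.** Give $e_sw^\alpha$ the weight $s+\omega|\alpha|$, where $\omega=h-\bar\nu+\frac12>6$. Then $J_{\nu,h}$ records exactly the monomials of weight less than $h+1$. For $(X,Y)\in E$ with $Y\neq0$, define $\psi_\varepsilon$ by
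$$x=\varepsilon^2X,\qquad y=\varepsilon^3\sqrt{Y^2+\varepsilon^{\omega-6}\zeta_1},\qquad w_i=\varepsilon^\omega\zeta_i\quad(i\ge2).$$
Thus $w_1-\varepsilon^6=\varepsilon^\omega\zeta_1$.

Expand the elements of $K$ using $w_1-\varepsilon^6$ in place of $w_1$. The coefficients converge as $\varepsilon\to0$. So $K$ has a bounded basis in which each element is one recorded monomial plus terms of weight at least $h+1$. Divide each element by $\varepsilon$ raised to the weight of its monomial. The pullbacks converge to $e_s(X,Y)$ for $s\le h$, and to $e_s(X,Y)\zeta_i$ for $s\le\nu$. These form the required basis. ∎

The *initial form* of a function at a point is its lowest homogeneous part. We use a classical fact:

(P) At a general point, the partial derivatives of an initial form of $K$ are again initial forms of $K$, or zero.

To see this, differentiate a family of elements with respect to the point.

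**Proof of Proposition 3(i).** We need the coefficients of $x^2,xy,y^2,x^3$ to be independent on the elements of multiplicity at least two.

Suppose there is a cubic initial form. Restrict it to the three coordinates of one of its monomials. It becomes a multiple of $u_1u_2u_3$, whose three partial derivatives are independent on a general plane. With (P), this proves the claim.

Otherwise, by (P), no element has multiplicity above two. The initial quadrics then form a space $\mathcal Q$ of dimension at least $z+1\ge4$. For a general vector $\xi$, the map $Q\mapsto Q(\xi,\cdot)$ has a nonzero kernel. It also has rank at least three. If not, the rational map defined by $\mathcal Q$ would have image at most a curve; a general line would cover that image, forcing $\dim\mathcal Q\le3$.

Hence $Q(\xi,\xi)$, $Q(\xi,\eta)$, $Q(\eta,\eta)$ and $Q(\xi,\theta)$ are independent for general $\eta,\theta$. Take a chart beginning with $x\xi+y\eta+x^2\theta$, where $\theta$ is large. ∎

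**Proof of Proposition 3(ii).** The argument is a stationarity argument, in the spirit of Blomenhofer and Casarotti (2023).

Suppose that $K$ carries $(\nu,h-1)$ but not $(\nu,h)$, where $h\ge2\nu+5$. Suppose also that $K_\varphi=K\cap\ker J_{\nu,h-1}$ is nonzero in a general chart $\varphi$. Only a finite jet of $\varphi$ matters, so the charts form an irreducible variety.

Some functional $\Delta$ vanishes on $K$ and equals the coefficient of $e_h$ plus a combination of the entries of $J_{\nu,h-1}$. It depends holomorphically on $\varphi$. Moving $\varphi$ along a vector field $\xi$ and differentiating gives
$$\Delta(\xi F)=0\qquad(F\in K_\varphi).\tag{1}$$

Let $\operatorname{ord}G$ be the order of $G(t^2,t^3,0)$, and write $G=G_0+\sum_iw_iG_i+O(w^2)$. On the cusp we have $\partial_yG=\partial_yG_0+2t^3G_1$. Hence
$$\operatorname{ord}G_i\ge\min\{\operatorname{ord}\nabla G-3,\ \operatorname{ord}G-6\}.\tag{2}$$
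Let $\rho_1$ be the least order of a first derivative of an element of $K_\varphi$, capped at $h-1$. Let $\rho_2$ be the least order of a second derivative, capped at $\nu+2$.

*Step 1: first derivatives vanish to high order.* Suppose a first derivative $G$ has order $\rho_1\le h-2$. Then $e_{h-\rho_1}G$ has order $h$. By (1), it has a nonzero coefficient at some $e_sw_i$ with $s\le\bar\nu$. The relation $y^2=x^3+w_1$ contributes only indices $s\ge h-6>\bar\nu$. So $h-\rho_1+\operatorname{ord}G_i\le\bar\nu$ for some $i$. By (2),
$$\rho_1=h-1,\qquad\text{or}\qquad\nu\ge2\ \text{ and }\ \rho_1\ge h-\nu+\max(0,\rho_2-3).$$
In both cases $\rho_1\ge\nu+5$.

*Step 2: $K_\varphi$ depends only on the center of the chart.* Put $s=\nu+4-\rho_2$ if $\nu\ge2$, and $s=2$ if $\nu=1$. Let $\xi$ have coefficients of order at least $s$, and let $F\in K_\varphi$. Step 1 gives $\operatorname{ord}\xi F\ge h+1$.

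If $\nu\ge2$, then $\operatorname{ord}\nabla(\xi F)\ge\nu+4$, so (2) gives $J_{\nu,h}(\xi F)=0$. The same holds for $\nu=1$, because $\xi F$ has multiplicity at least two and no $y^2$ term.

Take a family $F_\varepsilon\in K_{\varphi_\varepsilon}$ along $\xi$. Its derivative satisfies $J_{\nu,h-1}(\dot F+\xi F)=0$, so $\dot F\in K_\varphi$. Thus $K_\varphi$ is constant in the direction $\xi$.

Differentiating $\operatorname{ord}\nabla F_\varepsilon\ge\rho_1$ now gives $\operatorname{ord}\nabla(\xi F)\ge\rho_1$. If $s>2$, take $\xi$ to be $e_s$ times a coordinate field. This yields $\nu+4=s+\rho_2\ge\rho_1$, which is false. Hence $s=2$, and every field vanishing at the center is allowed.

*Step 3: the contradiction.* Each $F\in K_\varphi$ has order at least $h+1$ along a general cusp at the center. So the least multiplicity $\lambda$ in $K_\varphi$ is at least $(h+1)/2$.

Let $G\in K$ have multiplicity at least $\lambda-1$. Its terms $e_s$ have $s\ge h-1$, and its terms $e_sw_i$ have $s\ge h-5>\bar\nu$. So $G\in K_\varphi$ as soon as its coefficient of $e_{h-1}$ vanishes. The initial forms of degree $\lambda-1$ therefore span at most a line. By (P), an initial form of degree $\lambda$ is a power of a linear form. This is impossible, since its monomials are squarefree. ∎

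**Proof of Proposition 4.** Extend a chart of $Z$ by the coordinates $v_\beta=u_\beta-U_\beta(x,y)$, and put $U_0=1$. Then
$$\sum_\beta F_\beta u_\beta=G+\sum_{\beta\ge1}v_\beta F_\beta,\qquad G=\sum_\beta U_\beta F_\beta .$$
The coefficients of $e_s$, $s\le\nu$, in each $F_\beta$ with $\beta\ge1$ can be prescribed freely. It remains to reach every value of $J_{\nu,h}(G)$ with these coefficients equal to zero. Any further layers are handled by taking $U_\beta=0$.

Use the weights of Proposition 2 for $(\nu',\ell)$. Since $\omega>6$, the associated graded ring is $\mathbb C[t^2,t^3][w]$, with $e_s=t^s$. Every monomial recorded by $J_{\nu',\ell}$ is the leading term of an element of $K_\beta$. It suffices to work in the graded ring, where for $\beta\ge1$ we take
$$U_\beta=t^{\beta+1}\quad(\nu'=1),\qquad U_\beta=t^{\beta\nu'}(1+\beta t)\quad(\nu'\ge2).$$
The second choice is a limit: start from $e_{\beta\nu'}+\beta\delta^{-1}e_{\beta\nu'+1}$, multiply each term by $\delta$ raised to its weight, and let $\delta\to0$.

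The products $U_\beta t^s$ with $s\le\nu'$ span elements of every order other than $1$, up to $a\nu'$. For $\nu'\ge2$, the order $\beta\nu'+1$ comes from $U_\beta-t^{\nu'}U_{\beta-1}$. This gives all coefficients of $e_sw_i$ with $s\le\nu$.

Finally, take $t^s$ with $s\le\ell$ from layer $0$, and $U_\beta t^s$ with $\nu<s\le\ell$ from the other layers. By the hypothesis on $\ell$, their orders fill the whole range up to $h$. ∎

### S3 Splitting into layers

Let $Z^+$ be $Z$ together with a variable having $a$ modalities. Part (a) below is the splitting of Abo, Ottaviani and Peterson (2009). Part (b) is a specialization of the kind used by Lickteig (1985).

**Lemma 1.** *Distribute $k$ double points among the layers, with $k_\beta\le k'$ in layer $\beta$, and suppose $k'z+k\le M$. Assume one of the following:*

*(a) $k'$ general double points impose independent conditions on $V_Z$;*

*(b) $Z$ has two variables with $m\le m'$ modalities, $k'\le m/2$, and the points are distributed over a chosen set of at least two layers.*

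*Then $k$ general double points impose independent conditions on $V_{Z^+}$. The subspace they define specializes to $\bigoplus K_\beta u_\beta$, with $\dim K_\beta\ge M-k'z-k$. In case (a), $K_\beta$ is defined by $k_\beta$ double and $k-k_\beta$ simple general points. In case (b), each layer outside the chosen set receives $k$ general simple points.*

*Proof.* For (a), send $k_\beta$ of the points to the $\beta$-th coordinate point of $\mathbb P^{a-1}$. General simple points are independent as long as the dimension allows.

For (b), order the chosen layers cyclically, let $\beta'$ follow $\beta$, and let $\mathbf f_\beta$ be the basis of $\mathbb C^a$. Place the points of group $\beta$ at $x_i\otimes y_i\otimes(\mathbf f_\beta+\varepsilon\theta_i\mathbf f_{\beta'})$, with distinct $\theta_i$. Let $A$ be the span of the $x_i$, and $B$ the span of the $y_i$.

Differences of tangent vectors give $x_i\otimes y_j\otimes \mathbf f_{\beta'}$ for $i\ne j$. So the limit of the tangent spaces consists of:

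- $A\otimes\mathbb C^{m'}+\mathbb C^m\otimes B$ in layer $\beta$;
- $A\otimes B$ in layer $\beta'$;
- $k_\beta$ simple points in each other layer.

Since $k_\beta+k_{\beta'}\le m$, the two subspaces arriving in one layer are independent. The load on layer $\beta'$ is $k+k_{\beta'}(z+1-k_{\beta'})+k_\beta(k_\beta-1)$, which is at most $k+k'z$. ∎

Say that $Z$ *admits* $(k,\nu)$ if $k$ general double points impose independent conditions on $V_Z$, and the subspace they define carries $(\nu,2\nu+4)$.

**Lemma 2.** *Suppose that $Z$ admits $(k',\nu')$, with $k\le ak'$, $\nu'\le\nu\le a\nu'$ and $\nu\ge2$. Put $\kappa=3$ if $\nu'=1$, and $\kappa=4$ otherwise. If*
$$M\ge(k'+\nu')z+k+\nu+\kappa,$$
*then $Z^+$ admits $(k,\nu)$.*

*Proof.* Apply Lemma 1(a), and put $\ell=\nu+\bar\nu'+4$. Each layer has dimension at least $\ell+\nu'(z-1)$. By Proposition 3(ii), it carries $(\nu',\ell)$ before its simple points are imposed. It still does afterwards, since those points are general. Now apply Proposition 4 and semicontinuity. ∎

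### S4 Proof of Theorem 3.1

**Reductions.** The formula is always an upper bound.

Suppose the table is unbalanced. For $L\le\min(c,N')$, give the $\lambda_i$ distinct coordinate directions. Then $\Theta$ has rank $L\min(N',L+d)+(c-L)L$, as claimed. At $L=\min(c,N')$ this equals $N$, so larger $L$ follow.

Binary tables with $p\ge5$ have the expected dimension (Catalisano, Geramita and Gimigliano, 2011). Nonbinary balanced tables with $p\ge5$, $N\le15000$ and $LD<N$ are generically identifiable (Chiantini, Ottaviani and Vannieuwenhoven, 2014, Theorem 1.1). They therefore have dimension $LD-1$.

From now on, $N>15000$ and $3\le c\le N'-d$. Then $N'\ge123$, and $D\ge16$ because $N\le3\cdot2^{D-3}$. It suffices to treat $L=\lfloor N/D\rfloor$ and $L=\lceil N/D\rceil$. Both are at least $c$. Put $q=\lceil(N'-L)/d\rceil+1$. Then
$$\frac{N'-L}{d}<\frac{N'}{D}+\frac1d,\qquad 2\le q<\frac{N'}D+2.\tag{3}$$

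**The case $q\le b$.** Let $Z=\{1,\dots,p-2\}$ and $\ell=M-z+1$. Any block with at least three variables has $M\ge2z+2$. By Propositions 2 and 3, $V_Z$ degenerates to $H^0(\mathcal O(\ell\infty)\oplus\mathcal O^{z-1})$.

In the coordinates of variable $p-1$, substitute $u_\beta=e_{\beta+1}(X,Y)+\varepsilon v_\beta$. The functions $1,e_2,\dots,e_b$ are a basis of $H^0(\mathcal O(b\infty))$. Letting $\varepsilon\to0$ gives a further degeneration, to the sections of
$$\mathcal E=\mathcal O((\ell+b)\infty)\oplus\mathcal K\oplus\mathcal O(b\infty)^{z-1},\qquad \mathcal K=\ker\big(\mathcal O(\ell\infty)^b\to\mathcal O((\ell+b)\infty)\big).$$

The bundle $\mathcal K$ is semistable of slope $\ell-b/(b-1)$. Indeed, $\mathcal K^*(\ell\infty)$ is globally generated and has no trivial quotient. So each of its stable quotients of rank $\rho$ has degree at least $\rho+1$.

Since $M\ge8$ and $D\ge2b+2$, (3) gives
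$$\ell-\frac b{b-1}-1\ \ge\ \frac M2-\frac1{b-1}\ \ge\ \frac{Mb}{2b+2}+\frac1{b+2}\ >\ \frac{N'-L}d .$$
Also $b\ge q$. Proposition 1 now applies.

**The case $q>b$.** Section S5 proves the following.

**Lemma 3.** *There is $\mu$ with $2\le\mu\le q$ such that $Z_0$ admits $(k,\mu)$, where $k=q-\mu$. Moreover, either $k=0$ or $\mu(c-1)\ge2D+6$.*

Give $kc$ of the points coordinate vectors $\lambda_i$, with $k$ points for each coordinate. Each of the $c$ copies of $V_{Z_0}$ then receives $k$ double and $k(c-1)$ simple points. This leaves spaces $K_\alpha$ of dimension $N''=N'-kD$, and $L''=L-kc$ further points.

Put $h=N''-\mu(d-1)$. If $k=0$, then $h\ge2\mu+4$ by Lemma 3, and $L''\ge c$. If $k>0$, then $\mu\ge3$, and (3) gives
$$h-2\mu=\mu(c-1)-(qD-N')>6,\qquad L''>(\mu-2)c-1\ge c-1 .$$

By Proposition 3(ii), and since the simple points are general, $J_{\mu,h}$ is bijective on every $K_\alpha$ in one general chart. By Proposition 2, these spaces degenerate together to $H^0(\mathcal O(h\infty)\oplus\mathcal O(\mu\infty)^{d-1})$. Finally,
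$$(N''-L'')/d=(N'-L)/d-k\le\mu-1,$$
so Proposition 1 applies. The rank of $\Theta$ is therefore at least $kcD+\min\{cN'',L''D\}=\min\{N,LD\}$. ∎

### S5 Proof of Lemma 3

Consider a block with $j\ge3$ variables, sum of modalities $\sigma=z+j$, and largest modality $g$. We use these elementary bounds:

- $z\le(g-1)\log_gM$ and $z\le M/4+1$;
- $\sigma\le g\log_gM$, with $g$ replaced by $4$ if $g<4$;
- $\sigma\le M/6+5$ if $M/g\ge6$;
- $\sigma\le M/8+6$ if $M/g\ge8$ and $M\ge48$.

Suppose a variable with $a$ modalities is added to a block, and that neither involves the last two variables. Put $T=D-z-a$. Since $b,c\ge g'$, where $g'=\max(g,a)$, we have
$$T\ge2g'-2,\qquad N\le aM\,g'^2\,2^{T-2g'+2}.\tag{4}$$

**Lemma 4.** *Let $Z^+\subset\{1,\dots,p-2\}$ have at least three variables and size $M^+$. Then $k^+=\lceil qM^+/N'\rceil$ general double points impose independent conditions on $V_{Z^+}$.*

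*Proof.* Remove the largest variable, with $a$ modalities, leaving $Z$. Put $k=\lceil k^+/a\rceil$. By (3),
$$k<M/D+1+a^{-2},\qquad k^+<Ma/D+1+a^{-1}.$$

Suppose $Z$ has two variables, with $m\le m'$ modalities. Then $D\ge m+4m'-4$. This gives $k=1$ for $m\le3$, and $k\le m/2$ for $m\ge4$. By Lemma 1 and induction, it therefore suffices in all cases to show $kz+k^+\le M$.

If $k=1$, this follows from $D\ge3a$ and $z\le M/2$. Suppose $k\ge2$ and the inequality fails. Then $M/D>1-a^{-2}$ and $MT/D<z+z/a^2+1/a$. With $u=z/(a-1)$ and (4), we obtain
$$T<z+\frac{2z+a}{a^2-1},\qquad a^u\le M<\frac{au(u+4)}2 .$$

For $a\ge6$, the second inequality gives $z\le2a-3$. The first then contradicts $T\ge2a-2$.

For $a=2,3,4,5$, the inequalities give $z\le5,6,7,8$ and $T\le8,7,8,8$, respectively. For $a=2$ this means $D\le15$. For $a=3,4,5$ we have $M\le31$, and (4) gives $N\le7936$. Both are excluded. ∎

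**The chain of blocks.** Obtain $Z_1$ from $Z_0$ by removing variable $p-1$. Then obtain $Z_2,Z_3,\dots$ by repeatedly removing a smallest variable. Let $\beta_i$ be $N'$ divided by the size of $Z_i$, and put $q_i=\lceil q/\beta_i\rceil$. Stop at the first index $s\ge1$ such that
$$\beta_s(c-1)\ge2D+6,\tag{5}$$
or when only three variables remain.

For $p\ge6$, condition (5) holds when we stop. Otherwise write $\beta_s=b\beta'$, with $\beta'\ge2$. Then $D\le4b+c+\beta'-5$, so $\beta'(bc-b-2)<8b+2c-4$. This forces $(b-1)(c-5)<5$, and then $N\le b^4c\beta'\le7500$.

We treat two families at the end:

- (A) $p=5$, $m_1=m_2=2$ and $m_3<36$;
- (B) $p=5$ and (5) fails.

**Lemma 5.** *Outside (A), each $Z_i$ with $1\le i\le s$ satisfies*
$$M\ge q_iz+q_{i-1}+4 .$$
*The constant $4$ may have to be replaced by $3$ when $q_i=1$, or when $i=1$ and (5) holds for $\beta_1$. Moreover, $Z_s$ satisfies $M\ge(q_s+1)(z+1)$. In family (B), $M\ge144$.*

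*Proof.* Let $a$ be the number of modalities of the variable removed to reach $Z_i$. Put $T=D-z-a$ and $\tau=(D-z-1)/2\ge g-1$. Define
$$S=\frac{MT}D,\qquad \bar S=\frac{M\tau}D=\frac{M}{2+(z+1)/\tau}.$$
Then $\bar S\le S\le2\bar S$. By (3), $q_i<M/D+1+1/\beta_i$. Since the quantities compared are integers, the following conditions suffice.

- The first inequality holds if $S\ge\sigma+5$. With constant $3$, it holds if $S\ge\sigma+4$.
- The second inequality holds if $\bar S\ge\sigma$.
- For $i\ge2$, both hold if $S\ge2\sigma-3$.

*Case 1: $M\ge144$.* We show $\bar S\ge\sigma+5$. For $g\le16$, it suffices that
$$M\ge(\sigma+5)\Big(2+\log_gM+\frac1{g-1}\Big).$$
With the logarithmic bound on $\sigma$, this holds at $M=144$ for $3\le g\le16$, and at $M=256$ for $g=2$. It then holds for all larger $M$.

For $g\ge17$, write $M=gM'$. If $M'>g$, use $g^u\ge(gu+5)(u+2.1)$ with $u=\log_gM>2$. If $M'\le g$, it suffices that
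$$gM'\ge(g+M'+5)\Big(3+\frac{M'-1}{g-1}\Big).$$
For $M'=4$ this holds because $g\ge36$. For $M'\ge6$ it holds because $(g-4)(M'-4)\ge36$.

*Case 2: $M<144$, $i=1$, and (5) holds for $\beta_1$.* We show $\bar S\ge\sigma+4$. Since $q>b$, (3) gives $M>D(1-1/b)$. If $M\le36$, then $bc>416$ and $(b+c+2)(1-1/b)>40$, a contradiction. So $M\ge40$. Outside (A), we also have $M/g\ge6$.

Note that $\tau\ge\sqrt{15000/M}-1$. For $40\le M\le90$, it suffices that
$$M\ge\Big(\frac M6+9\Big)\Big(2+\frac{M/6+3}{\sqrt{15000/M}-1}\Big).$$
The right side is convex, and it is below $39.6$ and $84.3$ at the two endpoints.

For $M>90$, we have $(z+1)/\tau\le\log_{\tau+1}M+1/\tau\le2.25$. If $M/g\ge8$, use $M\ge4.25(M/8+10)$. If $M/g=6$, use $6g\ge(g+9)(3+4/(g-1))$.

*Case 3: $M<144$, $i=1$, and (5) fails for $\beta_1$.* The failure reads
$$(b-2)(c-3)<2z+10.\tag{6}$$
Here $c\ge\max(b,105/b)$ and $z\le(b-1)\log_b143$, which contradicts (6) for every $b\ge3$. So $b=2$, $M\in\{64,128\}$ and $c\ge59$. Then $S\ge58M/67\ge\sigma+5$, and $\bar S\ge M/3\ge\sigma$. This case cannot occur for $p=5$.

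*Case 4: $M<144$ and $i\ge2$.* Now $a$ is at most every modality in $Z_i$, and (5) fails for $\beta_{i-1}\ge g$. Using $N=Ma\beta_{i-1}c$ and $T\le c+\beta_{i-1}-2$, we obtain
$$D>\frac{5000}{aM}-\frac52,\qquad(\beta_{i-1}-2)(c-3)\le2(z+a)+7 .$$
If $g\ge9$, then $z+a\le g+8$, which contradicts the second inequality. So $g\le8$.

If $M<32$, then $D>51$. Hence $q_i=1$ and $q_{i-1}\le a$, and both assertions are immediate.

For $M\ge32$ we prove $S\ge2\sigma-3$, that is,
$$\frac{z+a}D+\frac{2\sigma-3}M\le1 .$$
For $32\le M<64$, we have $a\le3$ and $z+a\le\sigma\le13$. The left side is at most $13/(5000/(3M)-2.5)+23/M$. This bound is convex, and it is below $1$ at $M=32$ and $M=63$.

For $64\le M<144$, list the factorizations of $M$ with factors at most $8$, and bound $T$ from below by (4). The results are as follows, and each row sums to less than one.

| Range | $(z+a)/D$ at most | $(2\sigma-3)/M$ at most |
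|---|---|---|
| $g\ge6$, $M<100$ | $15/25$ | $25/64$ |
| $g\ge6$, $M\ge100$ | $17/27$ | $34/100$ |
| $g\le5$, $M<100$ | $14/22$ | $23/64$ |
| $g\le5$, $M\ge100$ | $17/25$ | $27/100$ |

This proves Lemma 5. ∎

**Lemma 3 outside (A) and (B).** Take $\mu=\min(q,\beta_s)$ and $k=q-\mu$. Put $\nu_i=\lceil\mu/\beta_i\rceil$ and $k_i=\lceil k/\beta_i\rceil$. Either $k=0$ or $\beta_i$ divides $\mu$, so $k_i+\nu_i=q_i$.

Let $i$ be the first index with $\nu_i=1$. Either $i=s$ or $k=0$. By Lemma 4, Lemma 5 and Proposition 3(i), $Z_i$ admits $(k_i,1)$. Lemmas 2 and 5 then carry us up the chain to $Z_0$.

**Family (A).** Put $g=m_3$, so that $Z_1$ has $M=4g$ and $z=g+1$. As in Case 2, $M>D(1-1/b)$ and $g\ge10$. Since $D=g+b+c$, (3) gives
$$q<4b/3+2,\qquad q<3g/2+5/2 .$$
Take $\mu=b-2$. Then $\mu(c-1)\ge2D+6$ and $k\le b$.

By Lemma 4 and Proposition 3(i), $Z_1$ admits $(1,1)$. Split with at most one double point per layer. Every layer carries $(1,b)$, because $q\le2g-3$ gives $M\ge2z+q+1$. Proposition 4 with $\ell=b$ yields $h=2b=2\mu+4$.

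**Family (B).** From (6) and $z\le3(b-1)$, we get $c<9+16/(b-2)$. Since $b^4c>15000$, it follows that $6\le b\le10$. If $m_1=2$, then (6) gives $c<7+16/(b-2)$ and $N\le13122$. So $m_1\ge3$. Since $M\ge144$, we also have $g=m_3\ge6$.

Take $\mu=\min(q,2b)$, noting that $2b(c-1)\ge2D+6$. By Lemmas 2 and 5, it suffices to show that $Z_1$ admits $(k_1,2)$, where $k_1=q_1-2$.

Let $M_2=m_1m_2\ge15$ and $z_2=m_1+m_2-2$ describe the first two variables. Then $M_2\ge2z_2+2$ and $z_2\le M_2/3+1$. Put $u=M_2/D$. We have
$$k_1<ug-\tfrac56,\qquad D\ge z_2+3g-2 .$$
Reserve two of the $g$ layers. Apply Lemma 1(b) to the others, with $k'=\lceil k_1/(g-2)\rceil$. Three inequalities are needed.

1. $M_2-k_1\ge z_2+5$. This follows from $k_1<M_2/3-5/6$.

2. $k'\le m_1/2$. If $m_1=3$, then $u<0.8$, so $k_1\le g-2$. If $m_1\ge4$, then $u\le m_1/4$, so $k_1/(g-2)<3m_1/8\le\lfloor m_1/2\rfloor$.

3. $M_2-k_1\ge k'z_2+2$. By the first inequality, we may assume $k'\ge2$. Then $ug>(k'-1)(g-2)+11/6$, and
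$$M_2-k_1>u(D-g)+\tfrac56,\qquad D-g\ge2z_2 .$$
If $k'\ge3$, then $2u>k'+5/18$, which suffices. If $k'=2$, then $u>1-1/(6g)$, which suffices when $D-g>2z_2$. If $D-g=2z_2$, all five modalities equal $g$, and $u>1.3$ suffices.

By Proposition 3(i) and the first inequality, the two reserved layers carry $(1,6)$. The other layers have dimension at least two, so the coefficients of $1$ and $x$ are independent on them. Proposition 4 shows that their sum carries $(2,8)$. This proves Lemma 3. ∎

### S6 Proof of Theorem 3.2

(i) Generic local identifiability means $\dim\mathcal M_L=LD-1$. When $LD>N$ this is impossible. When $LD<N$, apply Theorem 3.1.

(ii) Massarenti and Mella (2022, Theorem 1.5) prove the following for an irreducible nondegenerate variety of dimension $D-1$ in $\mathbb P^{N-1}$. If its Gauss map is nondegenerate, $(L+1)D\le N$, and its $(L+1)$-th secant variety has the expected dimension, then it is $L$-identifiable. Segre varieties have nondegenerate Gauss maps, so Theorem 3.1 gives (ii) for $N>15000$.

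For $N\le15000$, use Theorem 1.1 of Chiantini, Ottaviani and Vannieuwenhoven (2014). With $p\ge5$ and $LD<N$, its only exceptions are five classes on five binary variables, and unbalanced tables with $L\ge N'-d$. Our hypotheses exclude both.

(iii) We use Doob's martingale argument, as in Nobile (1994) and Miller (2023). The data determine the sampling distribution $P$, and are independent of $L$ given $P$. So the posterior of $L$ converges almost surely to the conditional law of $L$ given $P$. Let $\Pi_L$ be the prior law of $P$ given $L$. It assigns no mass to semialgebraic sets of dimension less than $\dim\mathcal M_L$.

If $L^*D<N$, then $\dim\mathcal M_{L^*}$ differs from every other $\dim\mathcal M_L$, by Theorem 3.1. Hence $\Pi_{L^*}$ is singular to all the other $\Pi_L$, and the limit is a point mass at $L^*$.

If $L^*D\ge N$, the parametrization with $L^*$ classes is a submersion at almost every parameter. Splitting one class in two gives a parameter with $L^*+1$ classes, the same $P$, and again a submersion. Thus $\Pi_{L^*}$ has a density, and the density of $\Pi_{L^*+1}$ is positive at $\Pi_{L^*}$-almost every $P$. The limiting posterior gives positive mass to $L^*+1$. ∎
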